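\documentclass[10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\SL}{\textnormal{SL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A uniform Northcott property for isogeny classes]{A uniform Northcott property for isogeny classes of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $\kappa$ such that, for every $X\geq 2$, every isogeny class of elliptic curves over $\Qbar$ contains at most $X^\kappa$ curves whose $j$-invariant has multiplicative height at most $X$. No assumption is made on fields of definition. For a fixed isogeny class, such a bound follows from a theorem of Szpiro and Ullmo, with constants depending on the class. To remove this dependence, we show that the modular curve $Y_0(N)$ has at most $N^{1/2+o(1)}$ non-CM algebraic points of bounded height, and we compare this with known results on isogenies and on images of Galois representations.

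As a corollary, there are only finitely many $\Q$-curves of bounded height over $\Qbar$, and the logarithmic height of a $\Q$-curve grows at least like the logarithm of the degree of its $j$-invariant.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $E$ be an elliptic curve over $\Qbar$. We write $h(E)$ for the absolute logarithmic Weil height of $j(E)$, we put $H(E)=e^{h(E)}$, and we write $h_F(E)$ for the stable Faltings height. Curves are considered up to $\Qbar$-isomorphism, and isogenies are taken over $\Qbar$. By Northcott's theorem, there are finitely many $E$ for which both $H(E)$ and the degree of $j(E)$ are bounded.

It is natural to ask for which sets of elliptic curves the bound on the degree can be dropped. One such set consists of the curves with complex multiplication.

\begin{theorem}[\cite{habegger-units}, \cite{BHK}]\label{cm}
There are absolute constants $c_1,c_2>0$ such that $h(E)\geq c_1\log|\Delta|-c_2$ whenever $E$ has CM by the order of discriminant $\Delta$.
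\end{theorem}

Another one is the isogeny class of a fixed curve, by the following result of Szpiro and Ullmo.

\begin{theorem}[\cite{szpiro-ullmo}]\label{su}
Let $E/\Qbar$ be a non-CM elliptic curve. If $C\subset E$ is a cyclic subgroup of order $N\geq 3$, then
$$h_F(E/C)=\tfrac12\log N+O_E(\log\log N).$$
\end{theorem}

It follows that the isogeny class of $E$ contains $X^{1/3+o(1)}$ curves $E'$ with $H(E')\leq X$, as $X\to\infty$. Mocz conjectured that an isogeny class of abelian varieties of any dimension has finitely many members of bounded Faltings height, and Kisin and Mocz \cite{kisin-mocz} deduced this from the Mumford--Tate conjecture.

These results concern one isogeny class at a time. The proof of Theorem \ref{su} uses Serre's open image theorem over a field of definition of $E$, and the constants depend on the Galois image over that field. Curves of bounded height can have arbitrarily large degree, so this leaves open whether an isogeny class can contain arbitrarily many curves of height below a given bound. In this article, we show that it cannot.

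The question is related to $\Q$-curves, whose definition we recall.

\begin{definition}
An elliptic curve over $\Qbar$ is a \emph{$\Q$-curve} if all of its conjugates under $\Gal(\Qbar/\Q)$ lie in one isogeny class.
\end{definition}

All CM curves are $\Q$-curves. Elkies \cite{elkies} showed that a non-CM $\Q$-curve is isogenous to one whose $j$-invariant lies in a compositum of quadratic fields; see also \cite{cremona-najman}. The compositum of all quadratic fields has finitely many elements of bounded height, by a theorem of Bombieri and Zannier \cite{bombieri-zannier}. However, the $j$-invariant of a $\Q$-curve usually lies outside this field.

We now state our results.

\begin{theorem}\label{main}
There is an absolute constant $\kappa$ with the following property. For every elliptic curve $E/\Qbar$ and every $X\geq 2$, there are at most $X^\kappa$ elliptic curves $E'/\Qbar$ which are isogenous to $E$ and satisfy $H(E')\leq X$.
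\end{theorem}

The isogeny estimates of Masser and W\"ustholz \cite{MW} and their refinements bound the degree of an isogeny in terms of the height and the degree of a field of definition. The next theorem shows that the heights of the two curves alone control the degree of the isogeny, apart from one prime factor.

\begin{theorem}\label{main-isogeny}
There is an absolute constant $\kappa$ with the following property. Let $X\geq2$, and let $E\to E'$ be a cyclic isogeny of degree $N>1$ between non-CM elliptic curves over $\Qbar$ with $H(E),H(E')\leq X$. If $\ell$ is the largest prime factor of $N$, then $N/\ell\leq X^\kappa$.
\end{theorem}

Both theorems rest on a count of the points of small height on $Y_0(N)$. For a point $x=(E,C)\in Y_0(N)(\Qbar)$, we put $T(x)=h(E)+h(E/C)$.

\begin{theorem}\label{main-count}
Let $0<\varepsilon<1$, let $N$ be sufficiently large in terms of $\varepsilon$, and let $0\leq T\leq(3-\varepsilon)\log N$. Then the number of non-CM points $x\in Y_0(N)(\Qbar)$ with $T(x)\leq T$ is at most $N^{1/2+\varepsilon}e^{T/6}$.
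\end{theorem}

Galois conjugate curves have the same height, so Theorem \ref{main} has the following consequence.

\begin{corollary}\label{qcurves}
Let $E/\Qbar$ be an elliptic curve, and let $d=[\Q(j(E)):\Q]$. The Galois conjugates of $E$ lie in at least $d/(2H(E))^\kappa$ different isogeny classes. In particular, if $E$ is a $\Q$-curve, then
$$h(E)\geq\kappa^{-1}\log d-\log2,$$
and there are only finitely many $\Q$-curves of bounded height.
\end{corollary}

\begin{remark}
Apart from the value of $\kappa$, these bounds have the right shape. For Theorem \ref{main}, we have seen that $\kappa\geq1/3$. For Corollary \ref{qcurves}, fix a non-CM curve over $\Q$ and take its quotient by a subgroup of large prime order $\ell$. This is a $\Q$-curve with $d=\ell+1$ and height $(6+o(1))\log d$. The value of $\kappa$ given by our proof is very large.
\end{remark}

\begin{remark}
We do not know whether the prime $\ell$ can be removed from Theorem \ref{main-isogeny}. By Lemma \ref{window}, it can be much larger than every fixed power of $X$ only if $[\Q(j(E),j(E')):\Q]=N^{1/2+o(1)}$.
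\end{remark}

In Section \ref{general}, we collect facts about heights and isogenies. In Section \ref{small}, we prove Theorem \ref{main-count}. We first construct an integer polynomial which is very small on $Y_0(N)$, and show that it vanishes to high order at every non-CM point of small height. This construction is an explicit form of the Minkowski argument in Zhang's theorem on successive minima \cite{zhang}. We then improve the resulting bound by moving the points along isogenies of small prime degree, much as translates by torsion points are used for subvarieties of tori in \cite{amoroso-david}. In Section \ref{large}, we rule out two independent isogenies of large degree between curves of small height, and deduce Theorems \ref{main} and \ref{main-isogeny}. Section \ref{applications} contains the proof of Corollary \ref{qcurves} and two further applications.

\section{General results}\label{general}

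Throughout, implied constants are absolute unless a dependence is indicated. We write $\psi(N)=N\prod_{p\mid N}(1+1/p)$ for the number of cyclic subgroups of order $N$ of an elliptic curve.

If $E$ has no CM and $E'$ is isogenous to $E$, then $\operatorname{Hom}(E,E')$ is generated by a cyclic isogeny. Hence $E'\cong E/C$ for exactly one cyclic subgroup $C\subset E$, and $\#C$ is the least degree of an isogeny from $E$ to $E'$.

The two heights of an elliptic curve are related as follows.

\begin{proposition}[{\cite[Proposition 2.1]{silverman-heights}}]\label{compare}
For every elliptic curve $E/\Qbar$,
$$-O(1)\leq h(E)-12h_F(E)\leq6\log(1+h(E))+O(1).$$
In particular, $h_F$ is bounded from below.
\end{proposition}

Let $\varphi:E\to E'$ be an isogeny of semistable elliptic curves over a number field $K$, and let $\omega_E$ and $\omega_{E'}$ be the modules of N\'eron differentials. By \cite[Lemma 5]{faltings},
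\begin{equation}\label{faltings}
h_F(E')=h_F(E)+\frac12\log\deg\varphi-\frac{\log[\omega_E:\varphi^*\omega_{E'}]}{[K:\Q]}.
\end{equation}
In particular, $h_F(E')\leq h_F(E)+\frac12\log\deg\varphi$. We also need the prime level case of Autissier's formula for the average height of the quotients of a curve.

\begin{proposition}[\cite{autissier}]\label{average}
Let $E/\Qbar$ be an elliptic curve and $p$ a prime. Then
$$\sum_G\bigl(h_F(E/G)-h_F(E)\bigr)=\frac{p-1}{2}\log p,$$
where $G$ runs over the $p+1$ subgroups of $E$ of order $p$.
\end{proposition}

These facts show that a cyclic isogeny between curves of small height only passes through curves of small height.

\begin{lemma}\label{intermediate}
There is an absolute constant $B_0\geq1$ with the following property. Let $B\geq B_0$, and let $C\subset E$ be a cyclic subgroup such that $h(E),h(E/C)\leq B$. Then $h(E/C')\leq3B$ for every subgroup $C'\subset C$.
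\end{lemma}

\begin{proof}
Let $N=\#C$, and put $E_n=E/C[n]$ for $n\mid N$. The index in \eqref{faltings} is multiplicative under composition. Using the dual isogeny, we see that its prime factors divide $\deg\varphi$. Its $p$-part therefore depends only on the $p$-part of $\ker\varphi$, and so
$$h_F(E_n)-h_F(E)=\sum_{p\mid N}g_p(\ord_pn),\qquad\text{where } g_p(i)=h_F(E_{p^i})-h_F(E).$$

We claim that $g_p$ is convex. For $0<i<\ord_pN$, the curves $E_{p^{i-1}}$ and $E_{p^{i+1}}$ are the quotients of $E_{p^i}$ by two different subgroups of order $p$. Apply Proposition \ref{average} to $E_{p^i}$. Each of the other $p-1$ terms of the sum is at most $\frac12\log p$, so these two terms have a nonnegative sum. This proves the claim.

By convexity, $g_p(i)+g_p(e-i)\leq g_p(0)+g_p(e)$ for $0\leq i\leq e=\ord_pN$. Summing over $p$ gives
$$h_F(E_n)+h_F(E_{N/n})\leq h_F(E)+h_F(E_N).$$
Proposition \ref{compare} now yields $h(E_n)-6\log(1+h(E_n))\leq2B+O(1)$, and the lemma follows.
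\end{proof}

The next two results give lower bounds for the degree of the field over which an isogeny is defined. The first is due to Gaudron and R\'emond, and the second is Lombardo's effective form of Serre's theorem.

\begin{theorem}[{\cite[Th\'eor\`eme 1.4]{gaudron-remond}}]\label{gr}
Let $E$ and $E'$ be elliptic curves over a number field of degree $D$. If they are isogenous over $\Qbar$, then there is an isogeny between them of degree
$$O\bigl(D^2\max\{1,h_F(E),\log D\}^2\bigr).$$
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{lombardo}}]\label{openimage}
There is an absolute constant $\gamma\geq1$ such that, for every non-CM elliptic curve $E$ over a number field $K$ of degree $d$, the image of $\Gal(\Qbar/K)$ in $\GL_2(\widehat\Z)$ has index
$$O\bigl((d\max\{1,h_F(E),\log d\})^\gamma\bigr).$$
\end{theorem}

\subsection{Isogeny graphs}

Let $\mathcal G_N$ be the graph whose vertices are the non-CM points of $Y_0(N)(\Qbar)$, and in which $(E,C)$ is joined to $(E/G,(C+G)/G)$ for every subgroup $G\subset E$ of prime order $\ell\nmid N$. This relation is symmetric, as one sees from the dual isogeny. For each prime $\ell\nmid N$, a vertex has $\ell+1$ neighbours of this form, and all of these neighbours are distinct because $E$ has no CM.

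Although every vertex has infinitely many neighbours, the finite subgraphs of $\mathcal G_N$ are sparse. This is a consequence of the edge isoperimetric inequality for the cube \cite{harper}, whose short proof in a weak form we include.

\begin{lemma}\label{sparse}
A set of $m\geq1$ vertices of $\mathcal G_N$ spans at most $m\log_2m$ edges.
\end{lemma}

\begin{proof}
We may assume that the vertices lie in the connected component of one point $(E,C)$. The vertices of this component correspond bijectively to the cyclic subgroups $G\subset E$ of order prime to $N$. Two of them are adjacent exactly when one subgroup has prime index in the other. Attach to $G$ the set of its nontrivial subgroups of prime power order. This set determines $G$, and the sets attached to adjacent vertices differ by one element.

It is therefore enough to show that among $m$ distinct finite sets, at most $m\log_2m$ pairs differ by one element. We use induction on $m$, the case $m=1$ being clear. Choose an element which belongs to some but not all of the sets. It divides them into two nonempty families, of sizes $m_1\leq m_2$. At most $m_1$ of the pairs have one member in each family, so the number of pairs is at most
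$$m_1\log_2m_1+m_2\log_2m_2+m_1=m_1\log_2(2m_1)+m_2\log_2m_2\leq m\log_2m.\qedhere$$
\end{proof}

\section{Points of small height on $Y_0(N)$}\label{small}

In this section, $N$ is a large integer and $\psi=\psi(N)$. The function field of $X_0(N)$ over $\Q$ is $\Q(j,j_N)$, where $j_N(\tau)=j(N\tau)$. It consists of the modular functions for $\Gamma_0(N)$ with rational $q$-expansion. Both $j$ and $j_N$ have degree $\psi$. They are related by the modular polynomial $\Phi_N\in\Z[U,V]$, which is irreducible and monic of degree $\psi$ in each variable.

\subsection{An auxiliary polynomial}

For a real polynomial $F$, we write $\|F\|_1$ and $\|F\|_2$ for the usual norms of its vector of coefficients, and $M(F)$ for its Mahler measure. Recall that $M$ is multiplicative and that $M(F)\leq\|F\|_2$. Moreover, $M(F)$ is at least the absolute value of the leading coefficient of $F$ in the lexicographic order.

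Cohen \cite{cohen} proved that the logarithm of the largest absolute value of a coefficient of $\Phi_N$ is
$$6\psi\Bigl(\log N-2\sum_{p\mid N}\frac{\log p}{p}+O(1)\Bigr).$$
The sum is $O(\log\log N)$, and every coefficient of $\Phi_N$ has absolute value at most $4^\psi M(\Phi_N)$. Hence
\begin{equation}\label{mahler}
\frac{\log M(\Phi_N)}{2\psi}\geq3\log N-O(\log\log N).
\end{equation}

\begin{lemma}\label{auxiliary}
Put $n=\psi^2$. There are polynomials $P\in\Z[U,V]$ and $\widetilde P\in\R[U,V]$, of degree at most $n$ in each variable, such that $P(j,j_N)=\widetilde P(j,j_N)$ is a nonzero function on $X_0(N)$ and
$$\frac1n\log\|\widetilde P\|_1\leq-3\log N+O(\log\log N).$$
\end{lemma}

\begin{proof}
Let $\Lambda$ be the lattice of integer polynomials of degree at most $n$ in each variable, with the norm $\|\cdot\|_2$. It has covolume $1$. Let $\Lambda_0\subset\Lambda$ consist of the multiples of $\Phi_N$. By Gauss's lemma, $\Lambda/\Lambda_0$ is torsion-free, and a basis of $\Lambda_0$ is given by the polynomials $U^aV^b\Phi_N$ with $0\leq a,b\leq n-\psi$.

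Order this basis lexicographically and apply the Gram--Schmidt process. Each of the resulting orthogonal vectors has the form $F\Phi_N$, where $F$ is a real polynomial with leading coefficient $1$. Its length is at least $M(F\Phi_N)\geq M(\Phi_N)$. Thus $\Lambda_0$ has covolume at least $M(\Phi_N)^{(n-\psi+1)^2}$ in its real span.

Project $\Lambda$ to the orthogonal complement of $\Lambda_0$. The image is a lattice whose covolume is the inverse of that of $\Lambda_0$, and whose rank is
$$r=(n+1)^2-(n-\psi+1)^2\leq2\psi n.$$
By Minkowski's theorem, it contains a nonzero vector $\widetilde P$ with
$$\log\|\widetilde P\|_2\leq\frac12\log r-\frac{(n-\psi+1)^2}{r}\log M(\Phi_N)\leq\frac12\log r-(n-2\psi)\frac{\log M(\Phi_N)}{2\psi}.$$
Since $\|\widetilde P\|_1\leq(n+1)\|\widetilde P\|_2$, the required bound follows from \eqref{mahler}.

Let $P\in\Lambda$ be a polynomial which projects to $\widetilde P$. Then $\Phi_N$ divides $P-\widetilde P$ and does not divide $P$. Hence $P(j,j_N)=\widetilde P(j,j_N)\neq0$.
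\end{proof}

\subsection{Derivatives along the modular curve}

Let $E_2,E_4,E_6$ be the Eisenstein series with constant term $1$, and let $\Delta=(E_4^3-E_6^2)/1728$. Put
$$w=E_6/E_4,\qquad W(\tau)=Nw(N\tau),\qquad G(\tau)=NE_2(N\tau)-E_2(\tau).$$
These are meromorphic modular forms of weight $2$ for $\Gamma_0(N)$ with rational $q$-expansions. Hence the four functions
$$s=\frac{j}{j-1728},\qquad t=\frac{j_N}{j_N-1728},\qquad\rho=\frac Ww,\qquad\eta=\frac Gw$$
belong to $\Q(j,j_N)$. They are regular at all non-CM points of $Y_0(N)$. Let $\delta$ be the derivation $12j\,\frac{d}{dj}$ of $\Q(j,j_N)$.

\begin{lemma}\label{derivatives}
Let $n\geq1$, $k\geq0$ and $0\leq a,b\leq n$ be integers. Then
$$\delta^k(j^aj_N^b)=j^aj_N^b\,Q_{k,a,b}(s,t,\rho,\eta),$$
where $Q_{k,a,b}$ is an integer polynomial of total degree at most $2k$, and $\|Q_{k,a,b}\|_1\leq(c(n+k))^k$ for an absolute constant $c$.
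\end{lemma}

\begin{proof}
Let $\theta=q\,\frac{d}{dq}$. Ramanujan's equations are
$$12\theta E_2=E_2^2-E_4,\qquad3\theta E_4=E_2E_4-E_6,\qquad2\theta E_6=E_2E_6-E_4^2.$$
They give $\theta j=-jw$ and $\theta j_N=-j_NW$, so $\delta=-12w^{-1}\theta$. Using $E_4=sw^2$ and $N^2E_4(N\tau)=tW^2$, they also give
\begin{align*}
12\,\theta w/w&=2E_2+(4-6s)w,\\
12\,\theta W/W&=2E_2+2G+(4-6t)W,\\
12\,\theta G&=2E_2G+G^2+sw^2-tW^2.
\end{align*}
It follows that $\delta j=12j$, $\delta j_N=12\rho j_N$, and
\begin{align*}
\delta s&=12s(1-s),&\delta\rho&=-\rho\bigl(2\eta+(4-6t)\rho-(4-6s)\bigr),\\
\delta t&=12\rho t(1-t),&\delta\eta&=-\eta^2-s+t\rho^2+(4-6s)\eta.
\end{align*}
The right-hand sides are integer polynomials of degree at most $3$ which do not depend on $N$. We use them to define $\delta$ on the polynomial ring in four variables. We may then take $Q_{0,a,b}=1$ and
$$Q_{k+1,a,b}=12(a+b\rho)Q_{k,a,b}+\delta Q_{k,a,b}.$$
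This step raises the degree by at most $2$ and multiplies the norm by $O(n+k)$.
\end{proof}

\begin{lemma}\label{heights}
Let $x\in Y_0(N)(\Qbar)$ be a non-CM point. Then the Weil heights of $s(x)$, $t(x)$, $\rho(x)$ and $\eta(x)$ are $O(T(x)+\log N)$.
\end{lemma}

\begin{proof}
This is clear for $s$ and $t$. Since $w^6/\Delta=(j-1728)^3/j^2$, we have
$$\rho^6=N^6\,\frac{\Delta(N\tau)}{\Delta(\tau)}\cdot\frac{(j_N-1728)^3j^2}{(j-1728)^3j_N^2},\qquad\eta^6=\frac{G^6}{\Delta}\cdot\frac{j^2}{(j-1728)^3}.$$
It therefore suffices to bound the height of $(F/\Delta)(x)$ for the two weight $12$ forms $F=N^{12}\Delta(N\tau)$ and $F=(NG)^6$. Their transforms $F|g$ under $g\in\SL_2(\Z)$ have the form
$$a^{12}\Delta\Bigl(\frac{a\tau+b}{d}\Bigr)\qquad\text{and}\qquad\Bigl(a^2E_2\Bigl(\frac{a\tau+b}{d}\Bigr)-NE_2(\tau)\Bigr)^6,$$
where $a,d>0$ and $b$ are integers with $ad=N$. These are power series in $q^{1/N}$ whose coefficients are algebraic integers.

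Consider the polynomial $\prod_g(Z-(F|g)/\Delta)$, where $g$ runs over $\Gamma_0(N)\backslash\SL_2(\Z)$. By the previous sentence, its coefficient of $Z^{\psi-i}$ is a polynomial in $j$ of degree at most $i$ with algebraic integer coefficients. Hence
$$|(F/\Delta)(x)|_v\leq\max\{1,|j(x)|_v\}$$
at every finite place $v$.

Now let $\tau$ lie in the standard fundamental domain of $\SL_2(\Z)$. Then $(a\tau+b)/d$ has imaginary part at least $\sqrt3/(2N)$. The Fourier coefficients of $E_2$ and $\Delta$ grow polynomially, so $|(F|g)(\tau)|\leq N^{O(1)}$. We also have $|\Delta(\tau)|^{-1}\ll\max\{1,|j(\tau)|\}$. Hence
$$|(F/\Delta)(x)|_v\leq N^{O(1)}\max\{1,|j(x)|_v\}$$
at every infinite place $v$. Summing over all places proves the lemma.
\end{proof}

\subsection{Counting the points}

\begin{proposition}\label{firstcount}
Let $0<\varepsilon<1$, and let $N$ be sufficiently large in terms of $\varepsilon$. Then there are $O(\psi/\varepsilon)$ non-CM points $x\in Y_0(N)(\Qbar)$ with $T(x)\leq(3-\varepsilon)\log N$.
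\end{proposition}

\begin{proof}
Let $n$, $P$ and $\widetilde P$ be as in Lemma \ref{auxiliary}, and put $f=P(j,j_N)$. This is a nonzero function with at most $2n\psi$ poles on $X_0(N)$, and hence with at most $2n\psi$ zeros, counted with multiplicity.

Let $x$ be a point as in the statement, and let $k=\ord_xf\geq0$. Since $j(x)\neq0,1728$, the function $j-j(x)$ is a local parameter at $x$, and the vector field $\delta$ does not vanish at $x$. Hence $\xi=(\delta^kf)(x)$ is a nonzero algebraic number.

We estimate $\xi$ with Lemma \ref{derivatives}. At the finite places we use $f=P(j,j_N)$, and at the infinite places we use $f=\widetilde P(j,j_N)$. Writing $|\alpha|_v^+=\max\{1,|\alpha|_v\}$, we obtain
$$|\xi|_v\leq c_v\bigl(|j(x)|_v^+\,|j_N(x)|_v^+\bigr)^n\bigl(|s(x)|_v^+\,|t(x)|_v^+\,|\rho(x)|_v^+\,|\eta(x)|_v^+\bigr)^{2k}.$$
Here $c_v=1$ if $v$ is finite, and $c_v=\|\widetilde P\|_1(c(n+k))^k$ if $v$ is infinite. Since $k\leq2n\psi$, we have $\log(c(n+k))=O(\log N)$. The product formula and Lemma \ref{heights} give
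$$0\leq\log\|\widetilde P\|_1+nT(x)+O(k\log N).$$
Dividing by $n$ and using Lemma \ref{auxiliary}, we get
$$\varepsilon\log N\leq O(\log\log N)+O\Bigl(\frac kn\log N\Bigr).$$
For $N$ large, this means that $k\gg\varepsilon n$. As $f$ has at most $2n\psi$ zeros, there are $O(\psi/\varepsilon)$ such points $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-count}]
Let $\Sigma$ be the set of non-CM points with $T(x)\leq T$, and let $S\supset\Sigma$ be the set of non-CM points with $T(x)\leq(3-\varepsilon/3)\log N$. By Proposition \ref{firstcount}, we have $\#S\ll_\varepsilon\psi$. Define $L$ by
$$12\log L=(3-\varepsilon/2)\log N-T,$$
so that $N^{\varepsilon/24}\leq L\leq N^{1/4}$.

Let $x\in\Sigma$, and let $y$ be a neighbour of $x$ in $\mathcal G_N$ arising from a prime $\ell\leq L$. Each of the two elliptic curves attached to $y$ is $\ell$-isogenous to the corresponding curve attached to $x$. By \eqref{faltings} and Proposition \ref{compare}, each of the two heights increases by at most $6\log\ell+O(\log\log N)$. Therefore
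$$T(y)\leq T+12\log L+O(\log\log N),$$
and $y\in S$ if $N$ is large.

At most $\log_2N$ primes divide $N$. So, for $N$ large, every point of $\Sigma$ has at least
$$\sum_{\ell\leq L,\ \ell\nmid N}(\ell+1)\gg\frac{L^2}{\log L}$$
neighbours in $S$. Lemma \ref{sparse}, applied to $S$, now gives
$$\#\Sigma\ll_\varepsilon\frac{\psi(\log N)^2}{L^2}=\psi(\log N)^2N^{-1/2+\varepsilon/12}e^{T/6}.$$
Since $\psi\ll N\log N$, the theorem follows.
\end{proof}

\section{Isogenies of large degree}\label{large}

\subsection{Possible degrees of fields of definition}

The exponent $1/2$ in Theorem \ref{main-count} is the same as the one that comes from Theorem \ref{gr}. As a result, the degree of the field generated by two isogenous curves of small height is almost determined by the degree of the isogeny.

\begin{lemma}\label{window}
For every $0<\varepsilon<1$ there is a constant $A_\varepsilon\geq1$ with the following property. Let $B\geq1$, and let $E\to E'$ be a cyclic isogeny of degree $N>e^{A_\varepsilon B}$ between non-CM elliptic curves with $h(E),h(E')\leq B$. Then
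$$N^{1/2-\varepsilon}\leq[\Q(j(E),j(E')):\Q]\leq N^{1/2+\varepsilon}.$$
\end{lemma}

\begin{proof}
Let $D$ be the degree in question. The isogeny defines a non-CM point of $Y_0(N)$. This point has at least $D$ Galois conjugates $x$, and all of them satisfy $T(x)\leq2B$. If $A_\varepsilon$ is large, then Theorem \ref{main-count}, with $\varepsilon/2$ in place of $\varepsilon$, gives
$$D\leq N^{1/2+\varepsilon/2}e^{B/3}\leq N^{1/2+\varepsilon}.$$

Both curves have models over $\Q(j(E),j(E'))$, and $N$ is the least degree of an isogeny between them. Theorem \ref{gr} and Proposition \ref{compare} give
$$N\ll D^2(B+\log D)^2\ll D^2(\log N)^2.$$
This implies the lower bound when $A_\varepsilon$ is large.
\end{proof}

\subsection{Eliminating two isogenies of large degree}

\begin{proposition}\label{two}
There is an absolute constant $A\geq1$ with the following property. Let $B\geq1$, and let $E_1\to E_0\to E_2$ be isogenies of degrees $N_1$ and $N_2$ whose composition is cyclic. If the three curves have no CM and $h(E_0),h(E_1),h(E_2)\leq B$, then
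$$\min\{N_1,N_2\}\leq e^{AB}.$$
\end{proposition}

\begin{proof}
Let $\gamma$ be as in Theorem \ref{openimage}, put $\varepsilon=1/(20\gamma)$, and let $A\geq A_\varepsilon$. Suppose that both degrees exceed $e^{AB}$. Passing to the dual isogenies if necessary, we may assume that $N_1\geq N_2$. Put
$$K=\Q(j(E_0)),\qquad K_1=K(j(E_1)),\qquad K_2=K(j(E_2)),\qquad d=[K:\Q].$$

We first show that $d$ is small. Lemma \ref{window} applies to each of the two isogenies and to their composition. It gives
$$(N_1N_2)^{1/2-\varepsilon}\leq[K_1K_2:\Q]\leq\frac{[K_1:\Q]\,[K_2:\Q]}{d}\leq\frac{(N_1N_2)^{1/2+\varepsilon}}{d}.$$
Hence $d\leq(N_1N_2)^{2\varepsilon}\leq N_1^{4\varepsilon}$.

Choose a model of $E_0$ over $K$, and let $I$ be the index of its Galois image in $\GL_2(\widehat\Z)$. Since $B\leq\log N_1$, Theorem \ref{openimage} gives
$$I\ll(N_1^{4\varepsilon}\log N_1)^\gamma=N_1^{1/5}(\log N_1)^\gamma.$$

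Write $E_1\cong E_0/C$ with $C$ cyclic of order $N_1$. The group $\GL_2(\widehat\Z)$ acts transitively on the $\psi(N_1)$ cyclic subgroups of this order, so $C$ has at least $\psi(N_1)/I$ conjugates over $K$. The quotients of $E_0$ by these subgroups have distinct $j$-invariants, which are conjugate to $j(E_1)$ over $K$. Therefore
$$N_1\leq\psi(N_1)\leq I\,[K_1:K]\leq I\,N_1^{1/2+\varepsilon}\ll N_1^{3/4}(\log N_1)^\gamma.$$
This bounds $N_1$ by an absolute constant. As $N_1>e^A$, we reach a contradiction if $A$ is large enough.
\end{proof}

\subsection{Counting the curves in an isogeny class}

Given $X\geq2$, we put
$$B=\max\{\log X,B_0\},\qquad R=e^{3AB},$$
where $B_0$ and $A$ are the constants from Lemma \ref{intermediate} and Proposition \ref{two}. Note that $R\leq X^{O(1)}$.

\begin{proof}[Proof of Theorem \ref{main-isogeny}]
Let $C$ be the kernel of the isogeny. For each $n\mid N$, the isogeny factors as $E\to E/C[n]\to E'$, and $h(E/C[n])\leq3B$ by Lemma \ref{intermediate}. Proposition \ref{two}, with $3B$ in place of $B$, shows that
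\begin{equation}\label{divisors}
\min\{n,N/n\}\leq R\qquad\text{for all }n\mid N.
\end{equation}

If $\ell>R$, this gives $N/\ell\leq R$. Suppose that $\ell\leq R$. If we had $N>R^3$, then multiplying the prime factors of $N$ together one at a time would produce a divisor $n$ with $R<n\leq R^2$, contrary to \eqref{divisors}. We conclude that
\begin{equation}\label{dichotomy}
N\leq R^3,\qquad\text{or}\qquad\ell>R\ \text{ and }\ N/\ell\leq R.
\end{equation}
In both cases $N/\ell\leq X^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $E$ has CM. Then so does every curve isogenous to it. By Theorem \ref{cm}, a CM curve $E'$ with $H(E')\leq X$ has discriminant $\Delta$ with $|\Delta|\leq X^{O(1)}$. The number of curves with a given discriminant $\Delta$ is its class number, which is $O(|\Delta|)$. This proves the theorem in the CM case.

Now suppose that $E$ has no CM. We may assume that its isogeny class contains a curve of the required height, and hence that $H(E)\leq X$. Call a subgroup $G\subset E$ \emph{exceptional} if its order is a prime greater than $R$ and $h(E/G)\leq3B$.

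There is at most one exceptional subgroup. Indeed, if $G$ and $G'$ are different subgroups of prime order, then the composition $E/G\to E\to E/G'$ is cyclic, where the first map is the dual of the quotient map. If both subgroups were exceptional, this would contradict Proposition \ref{two}.

Let $E'\cong E/C$ satisfy $H(E')\leq X$, where $C$ is cyclic. By \eqref{dichotomy} and Lemma \ref{intermediate}, either $\#C\leq R^3$, or $C$ contains an exceptional subgroup $G$ with index at most $R$. In the second case, $E'$ is the quotient of $E/G$ by a cyclic subgroup of order at most $R$. The number of cyclic subgroups of order at most $Y$ of an elliptic curve is
$$\sum_{n\leq Y}\psi(n)\leq\sum_{n\leq Y}\sum_{m\mid n}m\leq Y^2.$$
Hence there are at most $R^6+R^2\leq X^{O(1)}$ curves $E'$.
\end{proof}

\section{$\Q$-curves and other applications}\label{applications}

\begin{proof}[Proof of Corollary \ref{qcurves}]
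The curve $E$ has $d$ Galois conjugates, and all of them have height $H(E)$. By Theorem \ref{main} with $X=2H(E)$, an isogeny class contains at most $(2H(E))^\kappa$ of them. This is the first assertion.

For a $\Q$-curve, it says that $d\leq(2H(E))^\kappa$. Thus $\Q$-curves of bounded height have $j$-invariants of bounded degree, and there are finitely many of them by Northcott's theorem.
\end{proof}

In the same way, for fixed $m$ there are only finitely many elliptic curves of bounded height whose Galois conjugates lie in at most $m$ isogeny classes.

We end with two sets of elliptic curves which have bounded height but unbounded degree. For the second one, finiteness within a single isogeny class is due to Habegger \cite{habegger-special}.

\begin{corollary}
Let $\mathcal S$ be one of the following sets of elliptic curves over $\Qbar$.
\begin{enumerate}
\item The curves whose $j$-invariant is preperiodic for a fixed rational function in $\Qbar(z)$ of degree at least $2$.
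\item The smooth fibres of a fixed elliptic surface over $\Qbar$ with nonconstant $j$-invariant on which a fixed section of infinite order becomes a torsion point.
\end{enumerate}
Then there is a constant $c(\mathcal S)$ such that every isogeny class contains at most $c(\mathcal S)$ members of $\mathcal S$. Moreover, $\mathcal S$ contains only finitely many $\Q$-curves.
\end{corollary}

\begin{proof}
Preperiodic points of a rational function of degree at least $2$ have bounded height. In the second case, the parameters of the fibres have bounded height by Silverman's specialization theorem \cite{silverman-specialization}, and hence so do their $j$-invariants. The claims now follow from Theorem \ref{main} and Corollary \ref{qcurves}.
\end{proof}

\end{document}
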